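\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\ra}{\rangle}
\newcommand{\la}{\langle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\title{A Modified Energy Method for the Bardos--Tartar Conjecture in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\bf Abstract}\\
Bardos and Tartar conjectured that the solution map of the two-dimensional Navier--Stokes equations has dense range in the energy space. This was recently proved for periodic flows, by means of invariant sets attached to the eigenvalues of the Stokes operator. We prove the conjecture in the whole plane, where the spectrum is continuous, for every force in $L^2_{\rm loc}(\R;L^2)$. It follows that every finite-energy divergence-free field can be approximated by the values of solutions that exist for all positive and negative times. The proof regularizes the backward problem without adding dissipation. As in the inviscid regularization of Khouider and Titi, the small scales are penalized through a modified energy that the nonlinear term conserves. The same modified energy also yields the conjecture in smooth, bounded, simply connected domains with free boundary conditions.

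\section{Introduction}
We study the incompressible Navier--Stokes equations in the plane, with the viscosity scaled to one,
\begin{equation}\label{ns}
\partial_t u-\Delta u+(u\cdot\nabla)u+\nabla p=f,\qquad \dv u=0 .
\end{equation}
Let $H$ be the space of divergence-free fields in $L^2(\R^2)^2$, with norm $\|\cdot\|$ and inner product $\la\cdot,\cdot\ra$, and let $f\in L^2_{\rm loc}(\R;H)$. For $a\in H$ and $s\in\R$ there is a unique solution in $C([s,\infty);H)\cap L^2_{\rm loc}([s,\infty);H^1)$ with $u(s)=a$, see \cite{Lions,Temam}. We denote it by $u(t)=S(t,s)a$.

The backward problem for (\ref{ns}) is ill posed, and $S(t,s)$ is not onto for $t>s$. In their work on backward uniqueness, Bardos and Tartar \cite{BT} conjectured that the range of the Navier--Stokes solution map is nevertheless dense. This is not a general feature of parabolic equations. For $\partial_tu-\Delta u+u^3=0$, for instance, all solutions are bounded by $(2t)^{-1/2}$ at time $t$. Further examples are discussed in \cite{GT}.

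For periodic flows, Constantin, Foias, Kukavica and Majda \cite{CFKM} attached to each gap in the Stokes spectrum an invariant set of solutions that exist for all negative times. They proved that the union of these sets is dense in a norm weaker than that of $L^2$; see also \cite{Das,Vuk}. Barnes, Liew and Titi \cite{BLT} have now shown that this union is dense in $L^2$, which settles the periodic case. In the plane there are neither eigenvalues nor gaps. Nor does density on each torus pass to the limit of large period, since it gives no bound on the required data that is uniform in the period. To our knowledge the conjecture has remained open in the plane, and in general bounded domains.

Our method formally resembles the inviscid regularization of the surface quasi-geostrophic equation by Khouider and Titi \cite{KT}. They solve $\partial_t\tilde\theta+\dv(u\theta)=0$ with $\tilde\theta=(1-\alpha^2\Delta)\theta$. The conserved modified energy $\int\theta\tilde\theta$ then restrains the small scales by a penalty instead of by dissipation, and its small-scale part governs the convergence as $\alpha\to0$. The two-dimensional Euler equations already have such a structure for every $\alpha$. If $\psi$ is the stream function and $\omega=\Delta\psi$, they can be written as $\partial_t\tilde\theta+\dv(u\theta)=0$ with $\theta=\psi+\alpha^2\omega$ and $\tilde\theta=\alpha^2\omega$. The pairing $\int\theta\tilde\theta$ equals $-\alpha^2E(u)$, where
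\begin{equation}\label{E}
E(u)=\|u\|^2-\alpha^2\|\curl u\|^2 .
\end{equation}
We can therefore impose the penalty through conditions at the two ends of a time interval, and leave the equation unchanged.

The functional (\ref{E}) is not new. The inequality $E\ge0$ is the bound on the Dirichlet quotient used in \cite{CFKM}, and we also take from that paper the use of the Brouwer degree. The difficulty in the plane is that $E$ degenerates on the circle of wave vectors $\alpha|k|=1$. We meet it in two ways. We deform the terminal condition so that $E$ controls the local energy of the error. We then accept an error whose total energy is exponentially large, and remove it by waiting for a fixed multiple of the time gained.

Section 2 sets up the regularized problem on a large torus. Section 3 solves it, with bounds independent of the period. Section 4 proves strong convergence after the waiting time. In Section 5 we obtain the main result, Theorem \ref{main}:
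\[
\overline{S(t,s)H}=H\qquad\text{for all } s<t,
\]
and even the solutions defined for all real times have dense values at time $t$. Section 6 proves the same in bounded domains with free boundary conditions. The no-slip case is not covered.

\section{The regularized problem}
In Sections 2--4 we work on $\T_L=\R^2/(2\pi L\mathbb Z)^2$, $L\ge1$, with Lebesgue measure and wave vectors $k\in L^{-1}\mathbb Z^2$. Let $H_L$ be the space of divergence-free $L^2$ fields of mean zero, $\PP$ the orthogonal projection onto $H_L$, and $B(u)=\PP(u\cdot\nabla u)$. We write $S_L(t,s)$ for the solution map. No constant will depend on $L$ or $\alpha$.

We use the following classical facts \cite{Lions,Temam}, both on $\T_L$ and in the plane. The solution is jointly continuous in $(t,s,a)$ and satisfies the energy identity. It belongs to $C_tH^1\cap L^2_tH^2$ if $a\in H^1$. Any two solutions satisfy
\begin{equation}\label{stab}
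\|u(t)-\bar u(t)\|\le\|u(s)-\bar u(s)\|\exp\Big(C\int_s^t\|\nabla\bar u\|^2\,dr\Big).
\end{equation}
By scaling, the constants in (\ref{stab}), in $\|g\|_{L^4}^2\le C\|g\|\|\nabla g\|$ and in $\|g\|_{L^4}\le C\|g\|_{H^{1/2}}$, for $g$ of mean zero, are independent of $L$.

\subsection{The modified energy}
Let $0<\alpha\le1$ and put
\[
\lambda=\alpha^{-2},\qquad J=1+\alpha^2\Delta,\qquad \tilde u=Ju,
\]
so that $E(u)=\la u,\tilde u\ra$. Let $P$ be the projection onto the modes with $\alpha|k|\le1$, and $Q=1-P$. Then $E\ge0$ on the range of $P$ and $E\le0$ on the range of $Q$. We write $u^\perp=(-u_2,u_1)$.

\begin{lemma}\label{null}
For $u\in H_L\cap H^2$ and $g\in H_L\cap L^\infty$,
\begin{equation}\label{Bform}
\la B(u),g\ra=\int(\curl u)\,\tilde u^\perp\cdot g\,dx .
\end{equation}
Moreover, $\la B(u),u\ra=\la B(u),\tilde u\ra=0$.
\end{lemma}

{\em Proof:} By density we may take $u$ smooth. Let $\omega=\curl u$. Then $u\cdot\nabla u=\omega u^\perp+\frac12\nabla|u|^2$ and $\omega(\Delta u)^\perp=-\frac12\nabla\omega^2$. Hence $B(u)=\PP(\omega u^\perp)=\PP(\omega\tilde u^\perp)$, and all the assertions follow. \hfill$\Box$

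\begin{corollary}
If $u$ solves (\ref{ns}) on $[t_0,t]$ and $Qu(t_0)=0$, then
\begin{equation}\label{bal}
\lambda\int_{t_0}^te^{2\lambda(r-t)}\|\tilde u(r)\|^2\,dr\le E(u(t))+\alpha^2\int_{t_0}^t\|f\|^2\,dr .
\end{equation}
\end{corollary}

{\em Proof:} Since $\Delta u=\lambda(\tilde u-u)$, testing the equation with $\tilde u$ gives
\[
\frac{d}{dt}E(u)+2\lambda E(u)=2\lambda\|\tilde u\|^2+2\la f,\tilde u\ra\ge\lambda\|\tilde u\|^2-\alpha^2\|f\|^2 .
\]
Integrate, and use $E(u(t_0))\ge0$. \hfill$\Box$

\subsection{The terminal condition}
Suppose that $u(0)=v+q$, where $v$ is a low-frequency target. If we require $Pq=0$, then (\ref{bal}) bounds $|E(q)|$. However, the integral of $(\alpha^2|k|^2-1)^{-1}$ over $1<\alpha|k|<2$ diverges, so this bound does not control $q$ uniformly in $L$, even locally. We now construct a replacement for $P$.

Fix a smooth radial function $\chi_0$, supported in $\frac12\le|\xi|\le2$ and equal to one for $\frac34\le|\xi|\le\frac32$, with $0\le\chi_0\le1$. Let $\chi$ be the Fourier multiplier with symbol $\chi_0(\alpha k)$. Let $|x|_L$ be the distance from $x$ to $0$ in $\T_L$. For $\alpha\le\ell\le1$ define
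\[
\rho(x)=\Big(1+\frac{|x|_L}{\ell}\Big)^{-3/2},\qquad
[g]_y^2=\int_{\T_L}\rho(x-y)|g(x)|^2\,dx,\qquad N(g)=\max_y\,[g]_y .
\]
For $b\in C_c^\infty(\R^2)$, the multiplier $b_\alpha$ with symbol $b(\alpha k)$ is convolution over $\R^2$ with $\alpha^{-2}\check b(\cdot/\alpha)$. It satisfies
\begin{equation}\label{mult}
[b_\alpha g]_y\le C_b[g]_y,\qquad \|b_\alpha g\|_{L^\infty}\le C_b\,\alpha^{-1}N(g),
\end{equation}
where $C_b$ is bounded by a fixed Schwartz seminorm of $b$ and does not depend on $\ell$. The first bound follows from Minkowski's inequality and $\rho(x+x')\le(1+|x'|/\alpha)^{3/2}\rho(x)$. The second follows from the Cauchy--Schwarz inequality on squares of side $\alpha$. If $h=\chi g$, then $h$ and $\alpha\nabla h$ are obtained from each other by such multipliers, so
\begin{equation}\label{bern}
C^{-1}[h]_y\le\alpha[\nabla h]_y\le C[h]_y .
\end{equation}

\begin{lemma}\label{theta}
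There are absolute constants $\Lambda\ge1$ and $C$ such that the following holds when $\ell=\Lambda\alpha\le1$. There is a continuous map $\Theta:H_L\to PH_L$ with
\begin{equation}\label{close}
\|\Theta(q)-Pq\|\le\tfrac12\|q\| .
\end{equation}
If $q\in H_L\cap H^1$ and $\Theta(q)=0$, then $q$ has no modes with $\alpha|k|<\frac12$, and
\begin{equation}\label{coer}
N(\chi q)^2+\|\chi\tilde q\|^2+\|(1-\chi)q\|^2\le C\,\D(q),\qquad
\D(q):=-E(q)+\frac2L\|q\|^2 .
\end{equation}
In particular, $\D(q)\ge0$.
\end{lemma}

The proof uses Morawetz's multiplier \cite{Mor}, with a weight of the kind familiar from local smoothing estimates. Letting its center depend on the function itself is suggested by the interaction Morawetz inequality \cite{CKSTT}.

\medskip
{\em Proof:}
{\em Step 1. An expanding vector field.} Let $r=(1+|x|^2)^{1/2}$ and $\varphi=r-r^{1/2}$. Then $|\nabla^j\varphi|\le C_jr^{1-j}$ and
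\[
\nabla^2\varphi=\frac{1-\frac12r^{-1/2}}{r}\,(I-\nabla r\otimes\nabla r)+\frac14r^{-3/2}\,\nabla r\otimes\nabla r\ \ge\ \frac14r^{-3/2}I .
\]
Let $\eta$ be smooth, supported in $|x|\le2$ and equal to one for $|x|\le1$. Regard $m_0(x)=\eta(x/L)(\nabla\varphi)(x/\ell)$ as a field on $\T_L$. For $0\le j\le3$ we have $|\nabla^jm_0|\le C(\ell+|x|_L)^{-j}$. Where $|x|_L\ge L$, both $|\nabla m_0|$ and $\rho/\ell$ are at most $C/L$. Thus, on all of $\T_L$ and with $C$ independent of $\ell$,
\begin{equation}\label{m0}
\xi_i\xi_j\,\partial_im_{0,j}\ge\Big(\frac{\rho}{4\ell}-\frac CL\Big)|\xi|^2,\qquad
|\Delta\dv m_0|\le\frac{C\rho}{\ell^3},\qquad |m_0|+\alpha|\nabla m_0|\le C .
\end{equation}

{\em Step 2. A positive commutator.} For a probability measure $\mu$ on $\T_L$ put $m=m_0*\mu$ and
\[
K=\alpha\,\PP\chi\big(m\cdot\nabla+\tfrac12\dv m\big)\chi,\qquad \M=KJ-JK .
\]
On $H_L$ the operator $K$ is skew-adjoint and $\M$ is self-adjoint. Both act only on the modes with $\frac12\le\alpha|k|\le2$, and both have norm at most $C$. By (\ref{mult})--(\ref{m0}),
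\begin{equation}\label{Kw}
\|Kg\|\le C\|\chi g\|,\qquad [\chi Kg]_y\le C[\chi g]_y .
\end{equation}
Let $h=\chi g$. Integration by parts gives
\[
\la\M g,g\ra=-2\la Jg,Kg\ra
=2\alpha^3\int\Big(\partial_im_j\,\partial_ih\cdot\partial_jh-\frac14(\Delta\dv m)|h|^2\Big)dx .
\]
By (\ref{bern}) and (\ref{m0}) this is at least
\[
\Big(\frac c\Lambda-\frac C{\Lambda^3}\Big)\int[h]_y^2\,d\mu(y)-\frac CL\|g\|^2,
\]
with $c>0$ and $C$ independent of $\Lambda$. We fix $\Lambda$ so that the first coefficient is positive. Then, for an absolute constant $C_1$, the operator $\M_1=\M+C_1/L$ satisfies
\begin{equation}\label{pos}
\la\M_1g,g\ra\ge c\int[\chi g]_y^2\,d\mu(y),\qquad \|\M_1g\|^2\le C\la\M_1g,g\ra .
\end{equation}
The second inequality holds because $\M_1$ is nonnegative and bounded.

{\em Step 3. Definition of $\Theta$.} If $\chi q\ne0$, let $\mu$ be the probability measure with density proportional to $\big([\chi q]_y-\frac12N(\chi q)\big)_+$. If $\chi q=0$, let $\mu$ be uniform. With the corresponding $K$, set
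\[
q_\sigma=e^{-\sigma K}q,\qquad \Theta(q)=Pq_\varepsilon .
\]
Here $\varepsilon\in(0,1]$ is an absolute constant such that $\varepsilon C_1\le1$ and $\varepsilon\|K\|\le\frac12$ for every $\mu$. The group $e^{-\sigma K}$ is unitary, so $\|q_\varepsilon-q\|\le\varepsilon\|Kq\|$. This proves (\ref{close}). Together with (\ref{Kw}), it also proves continuity at the points where $\chi q=0$. At all other points the density of $\mu$, and hence $K$, depends continuously on $q$.

{\em Step 4. The estimate.} Suppose that $Pq_\varepsilon=0$. The modes of $q-q_\varepsilon$ lie in $\frac12\le\alpha|k|\le2$, so $q$ has no modes with $\alpha|k|<\frac12$. We have $E(q_\varepsilon)\le0$ and $\frac d{d\sigma}E(q_\sigma)=\la\M q_\sigma,q_\sigma\ra$. Therefore
\begin{equation}\label{budget}
|E(q_\varepsilon)|+\int_0^\varepsilon\la\M_1q_\sigma,q_\sigma\ra\,d\sigma+\frac1L\|q\|^2\le\D(q).
\end{equation}
By (\ref{Kw}) and Gronwall's lemma, $[\chi q_\sigma]_y\ge e^{-C\sigma}[\chi q]_y$. On the support of $\mu$ we have $[\chi q]_y\ge\frac12N(\chi q)$. Hence (\ref{pos}) and (\ref{budget}) give $N(\chi q)^2\le C\D(q)$.

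Let $P'$ be the projection onto the modes with $\alpha|k|\le2$. It commutes with $K$ and $J$. Since $Pq_\varepsilon=0$,
\[
\|P'Jq_\varepsilon\|^2\le3|E(q_\varepsilon)|,\qquad
\|(1-P')q\|^2=\|(1-P')q_\varepsilon\|^2\le\tfrac13|E(q_\varepsilon)| .
\]
Differentiating $e^{\sigma K}P'Jq_\sigma$ in $\sigma$, we find
\[
P'\tilde q=e^{\varepsilon K}P'Jq_\varepsilon-\int_0^\varepsilon e^{\sigma K}\M q_\sigma\,d\sigma .
\]
Thus $\|P'\tilde q\|^2\le C\D(q)$, by (\ref{pos}) and (\ref{budget}). This bounds $\chi\tilde q$. It also bounds $P'(1-\chi)q$, because $|1-\alpha^2|k|^2|\ge\frac7{16}$ wherever $\chi_0(\alpha k)\ne1$. This proves (\ref{coer}). \hfill$\Box$

\medskip
From now on $\ell=\Lambda\alpha$. Given $T>0$ and a target $v$, the {\em regularized problem} is
\begin{equation}\label{pb}
\begin{aligned}
&\partial_tu-\Delta u+B(u)=f\quad\text{for } t>-T,\\
&Qu(-T)=0,\qquad \Theta(u(0)-v)=0 .
\end{aligned}
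\end{equation}

\section{Existence for the regularized problem}
Fix $T>0$ and $M\ge1$. In this section and the next we assume that
\begin{equation}\label{data}
v\in H_L\text{ has no modes with }|k|>M,\qquad \|v\|\le M,\qquad \|f\|_{L^2(-T,21T;H_L)}\le M .
\end{equation}
Constants may now depend on $T$ and $M$.

\begin{theorem}\label{exist}
There is $\alpha_0=\alpha_0(T,M)>0$ such that, for $\alpha\le\alpha_0$ and $L\ge e^{13\lambda T}$, problem (\ref{pb}) has a solution for which $q=u(0)-v$ satisfies
\begin{equation}\label{bounds}
\|u(-T)\|\le e^{6\lambda T},\qquad \|q\|\le Ce^{4\lambda T},\qquad \D(q)\le C .
\end{equation}
\end{theorem}

{\em Proof:} Let $R=e^{6\lambda T}$. On the closed ball of radius $R$ in the finite-dimensional space $PH_L$ consider the continuous homotopy
\[
F_\kappa(a)=\Theta\big(S_L(0,-\kappa T)a-\kappa v\big),\qquad 0\le\kappa\le1 .
\]
By (\ref{close}), $\|F_0(a)-a\|\le\frac12\|a\|$, so $F_0$ has Brouwer degree one. It suffices to prove that every zero of every $F_\kappa$ lies in the open ball and obeys the last two bounds in (\ref{bounds}).

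Let $F_\kappa(a)=0$, $u(t)=S_L(t,-\kappa T)a$ and $q=u(0)-\kappa v$. All time integrals in this proof are over $[-\kappa T,0]$. For small $\alpha$ the energy identity gives $\|q\|\le2R$, and so $2\|q\|^2/L\le1$. By Lemma \ref{theta}, $v$ and $q$ have no common modes. Hence $E(u(0))\le M^2+E(q)$. Put $U=e^{\lambda t}u$. Then (\ref{bal}) yields
\begin{equation}\label{apriori}
\lambda\int\|\tilde U\|^2\,dt+\D(q)\le 2M^2+1 .
\end{equation}
Both terms on the left are nonnegative, so each is bounded.

It remains to estimate $Z=\max_t\|U(t)\|$. We have
\begin{equation}\label{Ueq}
\partial_tU+e^{-\lambda t}B(U)=\lambda\tilde U+e^{\lambda t}f,\qquad
\int\big(\lambda\|\tilde U\|+\|f\|\big)dt\le\frac C\alpha .
\end{equation}
Testing with $U$ gives
\begin{equation}\label{Z}
Z\le\|q\|+C/\alpha .
\end{equation}
By (\ref{close}), $\|Pq\|\le\frac12\|q\|$, and therefore $\|q\|\le2\|Qq\|=2\|QU(0)\|$. Now test (\ref{Ueq}) with $QU$, which vanishes at the initial time. Since $\la B(U),QU\ra=-\la B(U),PU\ra$, we obtain
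\begin{equation}\label{Z2}
Z^2\le\frac C{\alpha^2}+\frac{CZ}\alpha+Ce^{\lambda T}\int|\la B(U),PU\ra|\,dt .
\end{equation}

Let $\beta=e^{-3\lambda T}$. A field $g$ with $n$ modes satisfies $\|g\|_{L^\infty}\le Cn^{1/2}L^{-1}\|g\|$. There are at most $CL^2/\alpha^2$ modes with $\alpha|k|\le1$. Since $\beta L\ge1$, at most $C\beta L^2/\alpha^2$ of them satisfy $1-\alpha^2|k|^2\le\beta$. On the others the symbol of $J$ exceeds $\beta$. Consequently
\[
\alpha\|PU\|_{L^\infty}\le C\min\big\{\|U\|,\ \beta^{1/2}\|U\|+\beta^{-1}\|\tilde U\|\big\}.
\]
Also $\alpha^2\|\curl U\|^2=\|U\|^2-\la U,\tilde U\ra\le(\|U\|+\|\tilde U\|)^2$. By (\ref{Bform}),
\[
|\la B(U),PU\ra|\le C\lambda\big(\beta^{1/2}\|U\|^2\|\tilde U\|+\beta^{-1}\|U\|\|\tilde U\|^2\big).
\]
We insert this in (\ref{Z2}) and use (\ref{apriori}) and (\ref{Ueq}):
\[
Z^2\le\frac C{\alpha^2}+\frac{CZ}\alpha+\frac C\alpha e^{-\lambda T/2}Z^2+Ce^{4\lambda T}Z .
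\]
For small $\alpha$ the third term on the right is absorbed, and $Z\le Ce^{4\lambda T}$. Hence $\|q\|\le Ce^{4\lambda T}$ and $\|a\|\le e^{\lambda T}Z<R$. \hfill$\Box$

\section{Strong convergence after a waiting time}
The error $q$ in Theorem \ref{exist} need not be small. We show that the bound on its modified energy is enough to make its later effect small.

\begin{theorem}\label{conv}
Let $u$ be the solution given by Theorem \ref{exist}, and let $\bar u(t)=S_L(t,0)v$. Then
\[
\|u(21T)-\bar u(21T)\|\le C\alpha^{1/16}.
\]
\end{theorem}

{\em Proof:} All time norms are taken over $[0,21T]$. We subtract the heat flow of the large oscillating part of the data, as in \cite{CG}. Put
\[
z=e^{t\Delta}\chi q,\qquad w=u-z .
\]
Choose $b\in C_c^\infty(\R^2\setminus\{0\})$ equal to one on the support of $\chi_0$. Each Schwartz seminorm of $e^{-s|\xi|^2}b(\xi)$ is $O(e^{-cs})$ for $s\ge0$. So (\ref{mult}), (\ref{coer}) and (\ref{bounds}) give
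\begin{equation}\label{z}
\alpha\|z\|_{L^\infty}+\alpha^2\|\nabla z\|_{L^\infty}+\alpha N(\nabla z)+\|\tilde z\|\le Ce^{-c\lambda t}.
\end{equation}
The remainder satisfies $w(0)=v+(1-\chi)q$, which is bounded in $L^2$, and
\[
\partial_tw-\Delta w+B(w)=f-G,\qquad G=B(z)+\PP(z\cdot\nabla w+w\cdot\nabla z).
\]

By (\ref{Bform}) and (\ref{z}), $\|B(z)\|+\|\nabla z\|_{L^\infty}\le C\lambda e^{-c\lambda t}$, and the time integral of this function is bounded. The inequality
\[
\frac12\frac d{dt}\|w\|^2+\|\nabla w\|^2\le(\|f\|+\|B(z)\|)\|w\|+\|\nabla z\|_{L^\infty}\|w\|^2
\]
therefore bounds $w$ in $L^\infty_tL^2\cap L^2_tH^1$, and hence in $L^4_tL^4$. The same bounds hold for $\bar u$. Since $\|z\|_{L^2_tL^\infty}\le C$, we also obtain $\|G\|_{L^1_tL^2}\le C$.

Next we show that $G$ is small in a weaker norm. Divide $\T_L$ into equal squares $I$ of side between $1$ and $2$. By the definition of $N$,
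\[
\|\nabla z\|_{L^2(I)}\le C\alpha^{-3/4}N(\nabla z)\le C\alpha^{-7/4}e^{-c\lambda t}.
\]
For $g\in H_L\cap H^2$, formula (\ref{Bform}) and the embedding $H^2(I)\subset L^\infty(I)$ give
\[
|\la B(z),g\ra|\le C\sum_I\|\nabla z\|_{L^2(I)}\|\tilde z\|_{L^2(I)}\|g\|_{H^2(I)}
\le C\alpha^{-7/4}e^{-c\lambda t}\|g\|_{H^2}.
\]
The other part of $G$ is $\PP\dv(z\otimes w+w\otimes z)$. Its norm in $L^1_tH^{-1}$ is at most $C\|z\|_{L^1_tL^\infty}\le C\alpha$. Thus $\|G\|_{L^1_tH^{-2}}\le C\alpha^{1/4}$, and by interpolation
\[
\|G\|_{L^1_tH^{-1/2}}\le C\alpha^{1/16}.
\]

The difference $\delta=w-\bar u$ solves
\[
\partial_t\delta-\Delta\delta+\PP\dv(w\otimes\delta+\delta\otimes\bar u)=-G .
\]
Its initial value $(1-\chi)q$ is bounded in $L^2$ and has no modes with $\alpha|k|<\frac12$, so $\|\delta(0)\|_{H^{-1/2}}\le C\alpha^{1/2}$. Test the equation with $(1-\Delta)^{-1/2}\delta$, and put $Y=\|w\|_{L^4}+\|\bar u\|_{L^4}$. The quadratic terms contribute at most
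\[
CY\|\delta\|_{L^4}\|\delta\|\le CY\|\delta\|_{H^{1/2}}^{3/2}\|\delta\|_{H^{-1/2}}^{1/2}.
\]
By Young's inequality,
\[
\frac d{dt}\|\delta\|_{H^{-1/2}}^2+\|\delta\|_{H^{1/2}}^2\le C(1+Y^4)\|\delta\|_{H^{-1/2}}^2+2\|G\|_{H^{-1/2}}\|\delta\|_{H^{-1/2}} .
\]
Gronwall's lemma now gives $\|\delta\|_{L^2_tH^{1/2}}\le C\alpha^{1/16}$. In particular, $\|\delta(t_1)\|\le C\alpha^{1/16}$ for some $t_1\in[20T,21T]$. At that time
\[
\|z(t_1)\|\le e^{-\lambda t_1/4}\|q\|\le Ce^{-\lambda T}.
\]
Hence $\|u(t_1)-\bar u(t_1)\|\le C\alpha^{1/16}$, and (\ref{stab}) carries this bound to time $21T$. \hfill$\Box$

\section{Density in the plane}
We return to $\R^2$. A solution is called {\em eternal} if it is defined for all $t\in\R$, with values in $H$.

\begin{theorem}\label{main}
Let $f\in L^2_{\rm loc}(\R;H)$. Then $S(t,s)H$ is dense in $H$ for all $s<t$. Moreover, for every $t\in\R$, $v\in H$ and $\epsilon>0$ there is an eternal solution $u$ of (\ref{ns}) with $\|u(t)-v\|\le\epsilon$.
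\end{theorem}

{\em Proof:}
{\em Step 1. The limit of large period.} We claim that for every $T>0$,
\begin{equation}\label{gain}
S(21T,0)H\subset\overline{S(21T,-T)H}.
\end{equation}
By continuity it suffices to consider $S(21T,0)v$ for $v\in H$ with $\hat v\in C_c^\infty(\R^2\setminus\{0\})$. Let $v_L=\sum_{j\in\mathbb Z^2}v(\cdot+2\pi Lj)$. Let $f_L$ be the projection onto $H_L$ of the restriction of $f$ to $[-\pi L,\pi L]^2$. These data satisfy (\ref{data}) with one $M$ for all large $L$. Also $v_L\to v$ locally uniformly. For each compactly supported divergence-free test field $g$ we have $\la f_L,g\ra=\la f,g\ra$ once $L$ is large.

Fix $\alpha\le\alpha_0$, and let $u_L$ and $\bar u_L$ be the solutions in Theorem \ref{conv}, on $[-T,21T]$ and $[0,21T]$ respectively. By (\ref{bounds}) and the energy identity they are bounded in $L^\infty_tL^2\cap L^2_tH^1$, uniformly in $L$. Their time derivatives are then bounded in $L^2_tH^{-1}$. By the Aubin--Lions and Arzel\`a--Ascoli theorems, along a sequence $L\to\infty$ they converge strongly in $L^2_tL^2_{\rm loc}$, and weakly in $L^2_{\rm loc}$ at every time.

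The limits $u$ and $\bar u$ are weak solutions of (\ref{ns}) in $L^\infty_tH\cap L^2_tH^1(\R^2)$. Such solutions are unique, so $u(t)=S(t,-T)u(-T)$ and $\bar u(t)=S(t,0)v$. By Theorem \ref{conv} and weak lower semicontinuity,
\[
\|S(21T,-T)u(-T)-S(21T,0)v\|\le C\alpha^{1/16}.
\]
Letting $\alpha\to0$ proves (\ref{gain}).

{\em Step 2. Removing the waiting time.} Fix $t$, and put $\mathcal R(r)=\overline{S(t,t-r)H}$ for $r>0$. These sets decrease as $r$ increases. Applied to a time translate of $f$, (\ref{gain}) says that $\mathcal R(21T)\subset\mathcal R(22T)$ for every $T>0$. So $\mathcal R(r)$ is a closed set $\mathcal R$ independent of $r$. For any $v\in H$ we have $S(t,t-r)v\in\mathcal R$, and $S(t,t-r)v\to v$ as $r\to0$. Hence $\mathcal R=H$.

{\em Step 3. Eternal solutions.} We use the classical Mittag-Leffler argument. Let $u_0$ be the solution with $u_0(t)=v$. Suppose that $u_n$ is a solution on $[t-n,\infty)$. By Step 2 and (\ref{stab}) there is a solution $u_{n+1}$ on $[t-n-1,\infty)$ with
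\[
\max_{[t-n,\,t+n]}\|u_{n+1}-u_n\|\le2^{-n-1}\epsilon .
\]
The sequence converges in $H$, uniformly on compact time intervals. By continuity of the solution map its limit $u$ is an eternal solution, and $\|u(t)-v\|\le\epsilon$. \hfill$\Box$

\medskip\noindent
{\em Remark 1:}\\
By (\ref{stab}), every solution on a compact time interval is a uniform limit in $H$ of eternal solutions with the same force. The proof gives no bound on the growth of these solutions as $t\to-\infty$.

\section{Density in bounded domains with free boundary conditions}
Let $\Omega\subset\R^2$ be smooth, bounded and simply connected. We consider (\ref{ns}) with the free boundary conditions of J.-L.~Lions \cite{Lions},
\[
u\cdot n=0,\qquad \curl u=0\qquad\text{on }\partial\Omega .
\]
Now $H=\nabla^\perp H^1_0(\Omega)$. Let $\phi_j$ and $\lambda_j$ be the normalized Dirichlet eigenfunctions and the eigenvalues of $-\Delta$. The fields $e_j=\lambda_j^{-1/2}\nabla^\perp\phi_j$ form an orthonormal basis of $H$, and the Stokes operator $A=-\Delta$ satisfies $Ae_j=\lambda_je_j$ and $\|A^{1/2}u\|=\|\curl u\|$. We define $P$, $Q$ and $\tilde u=u-\alpha^2Au$ as before, with $\lambda_j$ in place of $|k|^2$. The classical facts recalled in Section 2 remain valid. So do Lemma \ref{null}, for $u\in D(A)$, and (\ref{bal}), with the same proofs.

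We need two spectral facts. First, $\lambda_j\ge cj$ by Weyl's law. Hence there are $\gamma>0$ and a sequence of values $\alpha\to0$, which we call {\em admissible}, with $|\lambda_j-\alpha^{-2}|\ge\gamma$ for all $j$.

Second, by the gradient estimate of Xu \cite{Xu}, if $r\ge1$ and $\phi$ is a combination of the $\phi_j$ with $r\le\lambda_j^{1/2}<r+1$, then $\|\nabla\phi\|_{L^\infty}\le Cr^{3/2}\|\phi\|_{L^2}$. Thus $g=\nabla^\perp\phi$ satisfies $\|g\|_{L^\infty}\le Cr^{1/2}\|g\|$. Let $P_*$ be the projection onto the modes with $|1-\alpha^2\lambda_j|\le\alpha^{2/3}$. These modes lie in $O(\alpha^{-1/3})$ such unit bands, so
\begin{equation}\label{cluster}
\|P_*g\|_{L^\infty}\le C\alpha^{-2/3}\|g\| .
\end{equation}

The deformation in Lemma \ref{theta} needs a large domain, so here we use $P$ in place of $\Theta$. We show that the modified energy of the error tends to zero.

\begin{theorem}\label{bdd}
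Let $f\in L^\infty_{\rm loc}(\R;H)$ and $T>0$, and let $v$ be a finite combination of the $e_j$. For every sufficiently small admissible $\alpha$ there is a solution on $[-T,0]$ with
\[
Qu(-T)=0,\qquad Pu(0)=v,\qquad \|u(0)-v\|^2\le\alpha/\gamma .
\]
Consequently, both conclusions of Theorem \ref{main} hold in $\Omega$.
\end{theorem}

{\em Proof:} Constants may depend on $\Omega$, $T$, $f$ and $v$.

{\em Step 1. Existence.} Use the homotopy of Theorem \ref{exist} with $\Theta=P$. At a zero we have $Pq=0$, and hence
\begin{equation}\label{gap}
\gamma\alpha^2\|q\|^2\le-E(q).
\end{equation}
So (\ref{bal}) bounds both $\alpha^2\|q\|^2$ and $\lambda\int\|\tilde U\|^2dt$. Then (\ref{Z}) gives $\|a\|\le C\alpha^{-1}e^{\lambda T}$. On a larger ball the degree is one, and a solution exists. By (\ref{gap}) it remains to show that $-E(q)\le\alpha^3$. We suppose the contrary.

{\em Step 2. Backward evolution.} Let $\Pi$ be the projection onto the span of a fixed finite set of the $e_j$, with $\Pi v=v$. Put
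\[
y=\Pi u,\qquad w=u-y,\qquad D=-E(w).
\]
We use the variable $s=-t/\alpha^2$ on $[0,s_0]$, where $s_0=2\log(1/\alpha)$, and denote $d/ds$ by a prime. Then $w(0)=q$, $D(0)>\alpha^3$, and
\[
u'=u-\tilde u+\alpha^2(B(u)-f).
\]
By (\ref{bal}), $E(u)\ge-1$ for small $\alpha$. Therefore
\begin{equation}\label{cap}
D=E(y)-E(u)\le\|y\|^2+1 .
\end{equation}
The identity $\la B(y+\tau w),\tilde y+\tau\tilde w\ra=0$ holds for all real $\tau$. Its coefficients of $\tau^2$ and $\tau^3$ give $\la B(u),\tilde w\ra=\la B(y),\tilde w\ra-\la B(w),\tilde y\ra$. Hence
\begin{equation}\label{Deq}
\tfrac12D'=D+\|\tilde w\|^2+\alpha^2\la B(w),\tilde y\ra-\alpha^2\la B(y)-f,\tilde w\ra .
\end{equation}
Put $z=e^{s\alpha^2A}P_*q$ and $\zeta=P_*w-z$. Let $[0,s_1]\subset[0,s_0]$ be the largest interval on which
\begin{equation}\label{boot}
\|y-v\|\le1,\qquad D\ge\tfrac12e^{2s}D(0),\qquad \alpha\|\zeta\|\le\alpha^{1/4}D^{1/2}.
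\end{equation}
All three inequalities are strict at $s=0$. We show that, for small $\alpha$, they are strict throughout $[0,s_1]$. On this interval $D\le C$ by (\ref{cap}). Set $X=(D+\|\tilde w\|^2)^{1/2}$, so that $X^2\ge\alpha^3/2$.

{\em Step 3. Growth of $D$.} For $s\le s_0$ we have $\|e^{s\alpha^2A}P_*\|\le2e^s$. Since $Pq=0$, we also have $\|P_*\tilde q\|^2\le\alpha^{2/3}D(0)$. With (\ref{gap}) and (\ref{boot}) this gives
\[
\alpha\|z\|+\alpha^2\|\curl z\|\le CX,\qquad \|\tilde z\|\le C\alpha^{1/3}X .
\]
Next, $w-z=\zeta+(1-P_*)w$ and $\|(1-P_*)w\|\le\alpha^{-2/3}\|\tilde w\|$. Using also $\alpha^2\|\curl w\|^2=\|w\|^2+D$, we obtain
\begin{equation}\label{wb}
\alpha\|w-z\|\le2\alpha^{1/4}X,\qquad \alpha\|w\|+\alpha^2\|\curl w\|\le CX .
\end{equation}
We estimate $\Pi B(z)$ by (\ref{Bform}), and $\Pi(B(w)-B(z))$ by the formula $\la B(w),e_j\ra=-\int w\otimes w:\nabla e_j\,dx$. The result is
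\begin{equation}\label{flux}
\alpha^2\|\Pi B(w)\|\le C\alpha^2\Big(\|\curl z\|\|\tilde z\|+\|w-z\|(\|w\|+\|z\|)\Big)\le C\alpha^{1/4}X^2 .
\end{equation}
The last term in (\ref{Deq}) is bounded in absolute value by $C\alpha^2X\le C\alpha^{1/2}X^2$. Thus
\[
D'\ge(2-C\alpha^{1/4})D+\|\tilde w\|^2 .
\]
Since $\alpha^{1/4}s_0\to0$, it follows that for $0\le\sigma\le s\le s_1$,
\[
e^{2(s-\sigma)}D(\sigma)+\int_\sigma^se^{2(s-r)}\|\tilde w\|^2\,dr\le\tfrac32D(s).
\]
So the second inequality in (\ref{boot}) is strict. We also get
\begin{equation}\label{Xint}
\int_0^se^{s-r}X^2\,dr\le3D(s),\qquad \int_0^se^{s-r}X\,dr\le Cs_0D(s)^{1/2}.
\end{equation}

{\em Step 4. The other two inequalities.} By (\ref{wb}) and (\ref{flux}),
\[
\|y'\|\le C\alpha^2(1+\|w\|)+\alpha^2\|\Pi B(w)\|\le C\big(\alpha^2+\alpha X+\alpha^{1/4}X^2\big).
\]
Hence $\|y-v\|\le C\alpha^{1/4}$, by (\ref{Xint}).

For small $\alpha$ we have $P_*y=0$. Therefore $\zeta'=\alpha^2A\zeta+\alpha^2P_*(B(u)-f)$, with $\zeta(0)=0$. By (\ref{Bform}) and (\ref{cluster}),
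\[
\|P_*B(w)\|\le C\alpha^{-2/3}\|\curl w\|\|\tilde w\| .
\]
Since $y$ is bounded in $C^1$, we have $\|B(u)-B(w)-f\|\le C(1+\|\curl w\|)$. Thus (\ref{wb}) and $X^2\ge\alpha^3/2$ give
\[
\alpha^3\|P_*(B(u)-f)\|\le C\big(\alpha^{1/3}X^2+\alpha X\big).
\]
Duhamel's formula, (\ref{Xint}) and $D\le C$ now yield $\alpha\|\zeta\|\le C\alpha^{1/3}D^{1/2}$.

All three inequalities in (\ref{boot}) are therefore strict, and $s_1=s_0$. But then $D(s_0)\ge\frac12\alpha^{-4}D(0)>\frac1{2\alpha}$, which contradicts (\ref{cap}) for small $\alpha$. This proves the estimate.

The fields $v$ are dense in $H$, and the origin of time is arbitrary. So $S(t,s)H$ is dense for all $s<t$. Step 3 of the proof of Theorem \ref{main} then gives the eternal solutions. \hfill$\Box$

\medskip\noindent
{\em Remark 2:}\\
On any flat torus (\ref{cluster}) follows by counting lattice points. The proof above then recovers the density of the range in the periodic case, which is due to \cite{BLT}. With no-slip boundary conditions the nonlinear term does not conserve $E$, and our method does not apply.

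\end{document}
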